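# The Katok–Katok conjecture in intermediate degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1995 A. and S. Katok conjectured that the cohomology of a standard partially hyperbolic action of $\mathbb Z^k$ or $\mathbb R^k$ reduces to constants in degrees $1,\dots,k-1$. We prove this for every exponentially mixing algebraic action. This includes all irreducible Weyl chamber flows, their restrictions and toral twists, and actions by ergodic automorphisms of nilmanifolds. The result holds for smooth cocycles, and for Hölder cocycles with an arbitrarily small loss of regularity. We also compute the top-degree cohomology. The proof resembles, at the cochain level, Deitmar's combination of contracting cones with Euler–Poincaré functions.

## 1. Introduction

### 1.1. The problem and previous results

Let $A=\mathbb Z^k$ or $\mathbb R^k$ act smoothly on a closed manifold $M$. Constant functions contribute a space of dimension $\binom kj$ to $H^j(A,C^\infty(M))$.

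**Conjecture** (Katok–Katok [KK1], intermediate degrees). *For a standard partially hyperbolic action with $k\ge2$, every smooth $j$-cocycle with $1\le j\le k-1$ is smoothly cohomologous to a constant one.*

They also conjectured Hölder and $C^1$ versions for Anosov actions, and a Livšic theorem in degree $k$. The best previous results are the following.

* **Degree one** is due to Katok and Spatzier [KS1, KS2]. It was extended by Gorodnik and Spatzier [GS] to ergodic nilmanifold automorphisms, and by Wang [W] to further partially hyperbolic actions.
* **Toral automorphisms**, in all degrees and in the smooth category, are due to Katok and Katok [KK1, KK2].
* **Weyl chamber flows** on irreducible quotients of $\mathrm{SL}(2,\mathbb R)^k$ and $\prod_i \mathrm{SO}^\circ(n_i,1)$ are due to Ramírez [R1, R2]. He also showed that the top-degree obstructions for these flows are the invariant distributions.
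* For volume-preserving Anosov actions, Guedes Bonthonneau, Guillarmou, Hilgert and Weich [GGHW] computed the cohomology with coefficients in a space of anisotropic *distributions*. They record the statement for smooth functions as a conjecture.

To my knowledge, no case with $2\le j<k$ was known for a simple Lie group or for a non-toral nilmanifold. An example is $H^2$ of the diagonal action on $\Gamma\backslash \mathrm{SL}(4,\mathbb R)$.

### 1.2. Results

Let $\alpha$ be a smooth action of $A$ on $M$ preserving a smooth positive probability density $\mu$. Put $T_af=f\circ\alpha(a)$ and $\langle f,g\rangle=\int fg\,d\mu$. Functions are complex valued; the real case follows by taking real parts. We make two assumptions.

**(H1) The action is algebraic.** There is a finite-dimensional real space $\mathfrak g$ of smooth vector fields which spans every tangent space and is preserved by $\mathrm{Ad}_aX:=T_{-a}XT_a$.

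**(H2) The action is exponentially mixing.** There are $m\in\mathbb N$ and $C,\delta>0$ such that
$$|\langle T_af,g\rangle|\le Ce^{-\delta|a|}\|f\|_{C^m}\|g\|_{C^m}$$
for all $a\in A$ and all smooth $f,g$ with $\int f\,d\mu=0$.

Let $\mathcal C^s$, $s\in\mathbb R$, be the Hölder–Zygmund spaces, with norms $\|\cdot\|_s$. For non-integer $s>0$ these are the usual Hölder spaces. For $0<r\le\infty$ put $V^r=\bigcap_{s<r}\mathcal C^s$, so that $V^\infty=C^\infty(M)$. Let $V_0^r$ be the subspace of functions of mean zero. Cohomology means continuous group cohomology.

**Theorem A.** *Assume (H1) and (H2). For $0\le j<k$ and $0<r\le\infty$,*
$$H^j(A,V^r)=H^j(A,\mathbb C)\cong\mathbb C^{\binom kj}.$$
*Primitives of mean-zero cocycles are given by one linear operator, which is bounded from $\mathcal C^{s'}$ to $\mathcal C^s$ whenever $0<s<s'<r$.*

To describe the top degree, let $D_i=T_{e_i}-1$ if $A=\mathbb Z^k$, and let $D_i$ be the $i$-th generating vector field if $A=\mathbb R^k$. For $f\in V_0^r$ put
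$$\Pi f=\int_AT_af\,da\in\mathcal D'(M),\qquad \operatorname{var}(f)=\int_A\langle T_af,\bar f\rangle\,da ,$$
where $da$ is counting or Lebesgue measure. A closed cone $\mathcal N\subset T^*M\setminus0$ is defined in §2. For a Weyl chamber flow it is the union of the nilradicals of the parabolic subalgebras containing $\operatorname{Lie}A$.

**Theorem B.** *Assume (H1) and (H2).*

1. *Let $f\in V_0^r$, where $r=\infty$ if $A=\mathbb R^k$. Then $f=\sum_iD_ig_i$ with $g_i\in V^r$ if and only if $\operatorname{var}(f)=0$.*
2. *The map $\Pi$ induces a linear isomorphism*
$$H^k(A,V_0^\infty)\ \cong\ \{u\in\mathcal D'(M): u\text{ is }A\text{-invariant},\ \langle u,1\rangle=0,\ \mathrm{WF}(u)\subset\mathcal N\}.$$

The next theorem covers non-uniform lattices. For a unitary representation on $\mathcal H$, let $\mathcal H^s$ ($s\in\mathbb Z$) be its Sobolev spaces and $\mathcal H^\infty$ its smooth vectors.

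**Theorem C.** *Let $A$ be a subgroup of a connected Lie group $G$, and let $(\pi,\mathcal H)$ be a unitary representation of $G$. Suppose that for some $m,C$ and $\delta>0$,*
$$|(\pi(a)v,w)|\le Ce^{-\delta|a|}\|v\|_{\mathcal H^m}\|w\|_{\mathcal H^m}\qquad(a\in A,\ v,w\in\mathcal H^\infty).$$
*Then $H^j(A,\mathcal H^\infty)=0$ for $j<k$. A vector $v\in\mathcal H^\infty$ is a top-degree coboundary if and only if $\int_A(\pi(a)v,v)\,da=0$. Primitives can be chosen with a loss of at most $2m+\dim G+2$ derivatives.*

**Corollary D.** *Let $G$ be connected and semisimple, with finite centre and no compact factors. Let $\Gamma$ be an irreducible cocompact lattice. Hypotheses (H1) and (H2), and hence the conjecture, hold for the following actions.*

1. *The action on $\Gamma\backslash G$ of any closed subgroup $A\cong\mathbb Z^k$ or $\mathbb R^k$ of a connected split Cartan subgroup.*
2. *The action of such an $A$ on $(\Gamma\ltimes\mathbb Z^d)\backslash(G\ltimes\mathbb R^d)$, where $G$ acts linearly on $\mathbb R^d$ without nonzero fixed vectors and $\Gamma$ preserves $\mathbb Z^d$.*
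3. *Any action of $\mathbb Z^k$ by automorphisms of a compact nilmanifold in which every nonzero element is ergodic.*

*The conjecture also holds for suspensions of these actions, and for their quotients by commuting compact groups. In particular it holds for all Weyl chamber flows associated with $(G,\Gamma)$. For a non-uniform irreducible lattice, Theorem C applies to $L^2_0(\Gamma\backslash G)$.*

Three further parts of the conjecture in [KK1] are not settled here: the Livšic property in degree $k$, the $C^1$ statement without loss, and non-invertible actions of $\mathbb Z_+^k$. Theorem B reduces the first to showing that a function with zero integrals on all compact orbits has zero mean and zero variance.

### 1.3. The method

Deitmar's Lefschetz formula [D, Ch. 4] combines two operations. For a parabolic subgroup $P$, one integrates over the cone $A_P^-$ which contracts the nilradical. On the Levi factor, where nothing is contracted, one inserts an Euler–Poincaré function. This function encodes an alternating sum which cancels everything induced from a proper parabolic subgroup and leaves only elliptic terms [D, Ch. 2].

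We carry out two similar operations on cochains instead of traces. We integrate a cocycle over the cones of a fan. For a Weyl chamber flow these are the closures of the cones $A_P^-$, and Stokes' formula passes between Levi subgroups of adjacent rank. We then combine the integrals in an alternating sum with microlocal cutoffs. Up to a coboundary, only one term survives. It lies in degree $k$, and it is given by an operator $E$ microsupported away from all the nilradicals. Thus $E$ plays the role of the Euler–Poincaré function. This construction resembles that of [D], but uses none of its theorems.

Several ideas are borrowed. As in Kottwitz's Euler–Poincaré functions [Ko], the cancellation comes from contractibility. The alternating sum is a noncommutative form of Weil's Čech–de Rham collating formula [BT, §9]. Orbit sums in distributions come from [KS1], and their combination with half-spaces and wavefront sets appears in [FKS]. The operator $\Pi$ was studied for Anosov flows by Guillarmou [Gu].

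## 2. Preliminaries

**The complex.** For a continuous Fréchet $A$-module $V$, let $\Omega^j(V)$ be the space of smooth $V$-valued $j$-forms on $\mathbb R^k$ such that
$$\omega(t+a)=T_a\,\omega(t)\qquad(t\in\mathbb R^k,\ a\in A).$$
With the exterior derivative in $t$, this complex computes $H^*(A,V)$. This is the de Rham theorem with local coefficients for $\mathbb Z^k$, and the van Est theorem for $\mathbb R^k$; see [BW, Ch. IX].

For $V=C^\infty(M)$ it is the usual complex of forms along the orbits of the action, or of its suspension when $A=\mathbb Z^k$. The bound in Theorem A refers to the norms $\sup_{t\in[0,1]^k}\|\omega(t)\|_s$. Since $V^r=\mathbb C\oplus V_0^r$, it suffices to study $V_0^r$.

**Lyapunov half-spaces.** The maps $\mathrm{Ad}_a$ commute. Grouping their joint generalized eigenspaces by the moduli of the eigenvalues gives a finite set $\Delta$ of linear functionals on $\mathbb R^k$ and an invariant decomposition $\mathfrak g=\bigoplus_{\chi\in\Delta}\mathfrak g_\chi$. With $n=\dim\mathfrak g$,
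$$\|\mathrm{Ad}_a|_{\mathfrak g_\chi}\|\le C(1+|a|)^ne^{\chi(a)}.\tag{1}$$
The functional $\chi=0$ is allowed. Put
$$H_\chi=\{v\in\mathbb R^k:\chi(v)\le0\},$$
$$U_\chi=\{(x,\xi)\in T^*M:\ \xi(X(x))\ne0\text{ for some }X\in\mathfrak g_\chi\}.$$
The sets $U_\chi$ are open cones, invariant under $A$ and under $\xi\mapsto-\xi$. By (H1) they cover $T^*M\setminus 0$. Define
$$\mathcal N=\Big\{\xi\in T^*M\setminus0:\ \bigcup_{\chi:\ \xi\in U_\chi}H_\chi\ne\mathbb R^k\Big\}.$$

**Pseudodifferential operators.** Let $\Psi^d$ denote the pseudodifferential operators of order $d$ on $M$. We use the following standard facts [H, §18.1], [T, Ch. 13], [Tr].

* Operators in $\Psi^d$ map $\mathcal C^{s+d}$ to $\mathcal C^s$ for all real $s$.
* The norms $\|\cdot\|_s$ are log-convex in $s$, up to constants.
* For $0<\vartheta<1$, real interpolation gives $(C^0,C^N)_{\vartheta,\infty}=(\mathcal C^0,\mathcal C^N)_{\vartheta,\infty}=\mathcal C^{\vartheta N}$.
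* If $L\in\Psi^d$ is elliptic on the microsupport of $R\in\Psi^0$, then $R=QL+S$ with $Q\in\Psi^{-d}$ and $S$ smoothing.

Call a family of operators *$\chi$-admissible* if it is bounded in $\Psi^0$ and its full symbols are uniformly of order $-\infty$ outside a fixed closed subcone of $U_\chi$. This property is preserved by transposition, and by multiplication on either side by bounded families in $\Psi^0$. Since $U_\chi$ is invariant, it is also preserved by conjugation by $T_a$ for $a$ in a bounded set.

## 3. Decay on half-spaces

Mixing gives decay of $T_af$ only as a distribution. After a microlocal cutoff, it gives decay in Hölder norms on a whole closed half-space.

**Lemma 1.** *Let $0<s<s'$, and let $f\in\mathcal C^{s'}$ have mean zero. Put $\ell=\dim M+1$. The following estimates hold with constants $C,\varepsilon>0$ independent of $f$, $g$ and $a$.*

*(a) For all $a\in A$ and $g\in\mathcal C^{s'}$,*
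$$|\langle T_af,g\rangle|\le Ce^{-\varepsilon|a|}\|f\|_{s'}\|g\|_{s'},\qquad \|T_af\|_{-\ell}\le Ce^{-\varepsilon|a|}\|f\|_{s'}.$$

*(b) Fix $c\ge0$ and a $\chi$-admissible family. For all $R$ in the family and all $a\in A$ with $\chi(a)\le c$,*
$$\|RT_af\|_s\le Ce^{-\varepsilon|a|}\|f\|_{s'}.$$

*Proof.* (a) We may assume $s'<1$. Smooth $f$ and $g$ at scale $1/\lambda$, keeping the mean of $f$ equal to zero. By (H2),
$$|\langle T_af,g\rangle|\le C\big(\lambda^{2m}e^{-\delta|a|}+\lambda^{-s'}\big)\|f\|_{s'}\|g\|_{s'}.$$
Taking $\lambda=e^{\delta|a|/(2m+s')}$ gives the first estimate. The second follows by testing against Littlewood–Paley kernels. At frequency $\lambda$ these have $\mathcal C^{s'}$ norm $O(\lambda^{\ell})$.

(b) Let $L=\sum_l X_l^2$, where $(X_l)$ is a basis of $\mathfrak g_\chi$. This operator is elliptic on $U_\chi$. Choose $N$ with $2N>s'$ and write $R=QL^N+S$, with $Q$ bounded in $\Psi^{-2N}$ and $S$ uniformly smoothing. We have
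$$L^NT_af=T_a\Big(\sum_l(\mathrm{Ad}_aX_l)^2\Big)^Nf .$$
Since $\chi(a)\le c$, estimate (1) shows that
$$\|RT_a\|_{C^{2N}\to\mathcal C^{2N}}\le C(1+|a|)^{2Nn}.$$
Also $\|RT_a\|_{C^0\to\mathcal C^0}\le C$. Interpolation gives
$$\|RT_af\|_{s'}\le C(1+|a|)^{2Nn}\|f\|_{s'}.$$
By (a), $\|RT_af\|_{-\ell}\le Ce^{-\varepsilon|a|}\|f\|_{s'}$. Since $-\ell<s<s'$, log-convexity proves (b) with a smaller $\varepsilon$. ∎

Part (a) shows that the integrals defining $\Pi f$ and $\operatorname{var}(f)$ converge.

## 4. Integration over cones

Decompose $\mathbb R^k$ into a finite fan of simplicial cones such that every $H_\chi$ is a union of cones. For example, cut by the coordinate hyperplanes and the hyperplanes $\ker\chi$ for $\chi\neq0$, and then subdivide barycentrically. For a Weyl chamber flow one can take the Weyl chambers and their faces.

The fan triangulates the unit sphere $\mathbb S\subset\mathbb R^k$. Let $K_q$ be the space of real simplicial chains spanned by the oriented simplices $[v_1,\dots,v_q]$ with $q$ vertices. Put $K_0=\mathbb R[\emptyset]$ and
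$$\partial[v_1,\dots,v_q]=\sum_{l=1}^q(-1)^{l-1}[v_1,\dots,\widehat{v_l},\dots,v_q].$$
Thus $K_*$ is the augmented chain complex of $\mathbb S$, shifted by one degree. The cycles in $K_k$ are the multiples of the fundamental cycle $[\mathbb S]$.

Let $\omega\in\Omega^j(V_0^r)$ be closed. Put $J_{[\emptyset]}\omega=\omega$ and
$$(J_{[v_1,\dots,v_q]}\omega)(t)=(-1)^q\int_{[0,\infty)^q}\iota_{v_1}\cdots\iota_{v_q}\,\omega\Big(t+\sum_l x_lv_l\Big)\,dx.\tag{2}$$
Extend this linearly to chains. The result is an equivariant form of degree $j-q$, and it is zero if $q>j$.

To check convergence, write
$$\sum_lx_lv_l=a+b,\qquad a\in A,\quad |b|\le\sqrt k.\tag{3}$$
Then $\omega(t+a+b)=T_a\omega(t+b)$. The $v_l$ are linearly independent, so $|a|\ge c_0|x|-\sqrt k$ for some $c_0>0$. By Lemma 1(a), the integral (2) and all its $t$-derivatives converge in $\mathcal C^{-\ell}$, locally uniformly in $t$.

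**Lemma 2.** *For every chain $C$ we have $dJ_C\omega=J_{\partial C}\omega$. With a suitable orientation of $\mathbb S$,*
$$J_{[\mathbb S]}\omega=\begin{cases}0,&j<k,\\[2pt] \int_{\mathbb R^k}\omega,&j=k.\end{cases}$$

*Proof.* Cartan's formula $d\iota_v+\iota_vd=\partial_v$ and the equation $d\omega=0$ give
$$d\,\iota_{v_1}\cdots\iota_{v_q}\omega=\sum_l(-1)^{l-1}\iota_{v_1}\cdots\widehat{\iota_{v_l}}\cdots\iota_{v_q}\,\partial_{v_l}\omega .$$
Integrate the $l$-th term in $x_l$. There is no contribution at infinity, so we obtain minus the value at $x_l=0$. This proves the first claim.

For $j<k$ the second claim holds for degree reasons. For $j=k$ and a positively oriented simplex, (2) is the integral of $\omega$ over the translate by $t$ of the corresponding cone, up to a sign depending only on $k$. These cones tile $\mathbb R^k$. ∎

A *word* is a tuple $\sigma=(\chi_0,\dots,\chi_p)\in\Delta^{p+1}$, with repetitions allowed. Let $\sigma^i$ be the word obtained by deleting the $i$-th letter. Put $H_\sigma=\bigcup_iH_{\chi_i}$.

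**Lemma 3.** *Put $C_\emptyset=[\emptyset]$. There are chains $C_\sigma\in K_{p+1}$, for $\sigma\in\Delta^{p+1}$ and $0\le p\le k-1$, with the following properties. Write $Z_\sigma=\sum_{i=0}^p(-1)^iC_{\sigma^i}$ for $0\le p\le k$.*

1. *If $p\le k-1$, then $C_\sigma$ is supported in $H_\sigma$ and $\partial C_\sigma=Z_\sigma$.*
2. *If $p=k$, then $Z_\sigma=m_\sigma[\mathbb S]$, where $m_\sigma=0$ unless $H_\sigma=\mathbb R^k$.*

*Proof.* The subcomplex $\mathbb S\cap H_\sigma$ is either the whole sphere or contractible. Indeed, suppose $v\notin H_\sigma$, so that $\chi_i(v)>0$ for all $i$. If $y\in\mathbb S\cap H_{\chi_i}$, then $\chi_i((1-\lambda)y-\lambda v)<0$ for $0<\lambda\le1$. Normalizing these vectors contracts $\mathbb S\cap H_\sigma$ to $-v/|v|$.

In both cases, every cycle in $K_p$ with $p\le k-1$ that is supported in $H_\sigma$ bounds a chain supported in $H_\sigma$.

Now induct on $p$. The chain $Z_\sigma\in K_p$ is supported in $H_\sigma$. It is a cycle, because the terms of $\partial Z_\sigma$ cancel in pairs. If $p\le k-1$, choose $C_\sigma$ with boundary $Z_\sigma$ and support in $H_\sigma$. If $p=k$, then $Z_\sigma$ is a multiple of $[\mathbb S]$, and a nonzero multiple has full support. ∎

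## 5. The homotopy formula

A *cutoff system* is a family of smooth $\Psi^0$-valued $p$-forms $w_\sigma$ on $\mathbb R^k$, indexed by $\sigma\in\Delta^{p+1}$ for $0\le p\le k$, with these properties.

* **(W1)** $w_\sigma(t+a)=T_aw_\sigma(t)T_{-a}$ for $a\in A$.
* **(W2)** $\sum_\chi w_{(\chi)}=\mathrm{Id}$. For every word $\tau$ of length between $1$ and $k$,
$$dw_\tau=\sum_{(\sigma,i):\ \sigma^i=\tau}(-1)^iw_\sigma .$$
* **(W3)** For every letter $\chi$ of $\sigma$, the coefficients of $w_\sigma(t)$, and each of their $t$-derivatives, form $\chi$-admissible families when $t$ ranges over a compact set.

**Lemma 4.** *Cutoff systems exist. Transposing all coefficients of a cutoff system gives another cutoff system.*

*Proof.* Choose a microlocal partition of unity: operators $\rho_\chi^0\in\Psi^0$ with microsupport in $U_\chi$ and $\sum_\chi\rho^0_\chi=\mathrm{Id}$. Any smoothing error in the sum can be absorbed into one term. Fix $\theta\in C_c^\infty(\mathbb R^k)$ with $\int_A\theta(t-a)\,da=1$ for all $t$. Define
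$$\rho_\chi(t)=\int_A\theta(t-a)\,T_a\rho^0_\chi T_{-a}\,da,\qquad w_\sigma=\rho_{\chi_0}\,d\rho_{\chi_1}\wedge\dots\wedge d\rho_{\chi_p}.$$
The operators are composed in the order written. They need not commute.

Property (W1) is immediate. For (W3), the factor belonging to the letter $\chi$ is $\chi$-admissible and the other factors are bounded in $\Psi^0$. The same holds after differentiating in $t$, since the derivatives fall on $\theta$.

For (W2), note that $\sum_\chi\rho_\chi=\mathrm{Id}$, so $\sum_\chi d\rho_\chi=0$. Insert a letter into $\tau$ at position $i$ and sum over that letter. For $i\ge1$ the result is zero. For $i=0$ it is $dw_\tau$.

Finally, the identities (W2) are linear in the $w_\sigma$, so they survive transposition. So do (W1) and (W3), because $T_a^\top=T_{-a}$ and $U_\chi=-U_\chi$. ∎

Given a cutoff system, put $\epsilon_p=(-1)^{p(p-1)/2}$ and define the operator-valued $k$-form
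$$E=-\epsilon_{k-1}\sum_{\sigma\in\Delta^{k+1}}m_\sigma w_\sigma .$$
If $m_\sigma\ne0$, then $H_\sigma=\mathbb R^k$, so $\bigcap_{\chi\in\sigma}U_\chi$ is disjoint from $\mathcal N$. By (W3), $E$ and its derivatives are microsupported away from $\mathcal N$, locally uniformly in $t$.

**Proposition 5.** *For closed $\omega\in\Omega^j(V_0^r)$ define*
$$h\omega=\sum_{p=0}^{k-1}\epsilon_p\sum_{\sigma\in\Delta^{p+1}}w_\sigma\wedge J_{C_\sigma}\omega .$$
*Then $h\omega\in\Omega^{j-1}(V^r)$, and $h$ is bounded from $\mathcal C^{s'}$ to $\mathcal C^s$ for $0<s<s'<r$. Moreover*
$$\omega=d\,h\omega\quad\text{if }j<k,\qquad\qquad \omega=d\,h\omega+E\int_{\mathbb R^k}\omega\quad\text{if }j=k.\tag{4}$$

*Proof.* **Regularity.** The form $h\omega$ is equivariant by (W1). Consider a simplex $[v_1,\dots,v_q]$ occurring in $C_\sigma$. Each $\mathbb S\cap H_\chi$ is a subcomplex, so this simplex lies in $H_\chi$ for some letter $\chi$ of $\sigma$.

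Each coefficient of $w_\sigma\wedge J_{[v_1,\dots,v_q]}\omega$, and each of its $t$-derivatives, is a finite linear combination of integrals
$$\int_{[0,\infty)^q}R(t)\,F\Big(t+\sum_lx_lv_l\Big)\,dx .$$
Here $F$ is a derivative of a coefficient of $\omega$, and $R(t)$ is $\chi$-admissible by (W3).

With the notation (3), the integrand is $R(t)T_aF(t+b)$. Since $a+b\in H_\chi$, we have $\chi(a)\le\sqrt k\,\|\chi\|$. Lemma 1(b) bounds the $\mathcal C^s$ norm of the integrand by
$$Ce^{-\varepsilon|a|}\,\|F(t+b)\|_{s'}.$$
So the integrals converge in $\mathcal C^s$ for every $s<r$, locally uniformly in $t$. This proves $h\omega\in\Omega^{j-1}(V^r)$. The case without $t$-derivatives gives the stated bound.

**The identity.** We compute with $\mathcal C^{-\ell}$-valued forms. Put
$$B_p=\sum_{\sigma\in\Delta^{p+1}}w_\sigma\wedge J_{C_\sigma}\omega\quad(0\le p<k),$$
$$Y_p=\sum_{\sigma\in\Delta^{p+1}}w_\sigma\wedge J_{Z_\sigma}\omega\quad(0\le p\le k).$$
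By (W2) and the definition of $Z_\sigma$,
$$Y_0=\omega,\qquad Y_{p+1}=\sum_{\tau\in\Delta^{p+1}}dw_\tau\wedge J_{C_\tau}\omega .$$
By Lemmas 2 and 3, $dJ_{C_\sigma}\omega=J_{Z_\sigma}\omega$. The Leibniz rule therefore gives
$$dB_p=Y_{p+1}+(-1)^pY_p .$$
Since $(-1)^p\epsilon_p=-\epsilon_{p-1}$ for $p\ge1$, the sum telescopes:
$$d\,h\omega=\sum_{p=0}^{k-1}\epsilon_p\,dB_p=\omega+\epsilon_{k-1}Y_k=\omega-E\,J_{[\mathbb S]}\omega .$$
The second part of Lemma 2 now gives (4). ∎

**Proof of Theorem A.** Let $j<k$. By (4), every closed form in $\Omega^j(V_0^r)$ has the primitive $h\omega$. Subtracting its mean gives a primitive with values in $V_0^r$. Hence $H^j(A,V_0^r)=0$. Finally, $H^j(A,\mathbb C)=\Lambda^j(\mathbb R^k)^*\otimes\mathbb C$. ∎

## 6. The top degree: proof of Theorem B

To a form $\omega=F(t)\,dt_1\wedge\dots\wedge dt_k$ in $\Omega^k(V_0^r)$ attach the function
$$f=F(0)\quad(A=\mathbb R^k),\qquad\qquad f=\int_{[0,1]^k}F(t)\,dt\quad(A=\mathbb Z^k).$$
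Then $\int_{\mathbb R^k}\omega=\Pi f$. If $\omega$ is exact, then $f\in\sum_iD_iV^r$. This is immediate for $\mathbb R^k$, and it is Stokes' formula on the unit cube for $\mathbb Z^k$.

Every $f$ as in Theorem B arises from some form $\omega_f$. For $\mathbb R^k$ take $F(t)=T_tf$. For $\mathbb Z^k$ take $F(t)=\sum_a\theta_0(t-a)T_af$, where $\theta_0\in C_c^\infty((0,1)^k)$ has integral one.

**Part 1.** By Lemma 1(a), the form $(f,g)\mapsto\int_A\langle T_af,\bar g\rangle\,da$ is continuous on $V_0^r$. It is Hermitian. It is positive semidefinite, since dominated convergence gives
$$\operatorname{var}(f)=\lim_{N\to\infty}N^{-k}\Big\|\int_{A\cap[0,N)^k}T_af\,da\Big\|_{L^2}^2 .$$
By the Cauchy–Schwarz inequality and the density of smooth functions in $V^r$, we have $\operatorname{var}(f)=0$ if and only if $\Pi f=0$.

If $\Pi f=0$, then $\omega_f$ is exact by (4), so $f=\sum_i D_ig_i$. Conversely, suppose $f=\sum_iD_ig_i$. We may take each $g_i$ of mean zero. Then $\Pi f=\sum_iD_i\Pi g_i=0$, because each $\Pi g_i$ is invariant.

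**Part 2.** The map $\omega\mapsto\int_{\mathbb R^k}\omega$ vanishes on exact forms. By (4) it is injective on cohomology. Its values are invariant and annihilate constants. It remains to identify the image.

*The wavefront condition.* Let $f\in V_0^\infty$, and let $\xi\notin\mathcal N$ be nonzero. Choose $R\in\Psi^0$ elliptic at $\xi$ and microsupported in $\bigcap_{\chi:\,\xi\in U_\chi}U_\chi$. The corresponding sets $H_\chi$ cover $\mathbb R^k$. By Lemma 1(b), $RT_af$ decays exponentially on all of $A$ in every $\mathcal C^s$. Hence $R\Pi f$ is smooth, and $\xi\notin\mathrm{WF}(\Pi f)$.

*Surjectivity.* Let $u$ be invariant, with $\langle u,1\rangle=0$ and $\mathrm{WF}(u)\subset\mathcal N$. Write $E=e(t)\,dt_1\wedge\dots\wedge dt_k$. Since $E$ is microsupported away from $\mathcal N$, we have $Eu\in\Omega^k(V^\infty)$. Let $\omega$ be its mean-zero part. We show that $\int_{\mathbb R^k}\omega=u$.

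Let $\varphi\in V_0^\infty$, and let $\theta$ be as in Lemma 4. Then
$$\Big\langle\int_{\mathbb R^k}\omega,\varphi\Big\rangle=\int\theta(t)\,\langle e(t)u,\Pi\varphi\rangle\,dt=\int\theta(t)\,\langle u,e(t)^\top\Pi\varphi\rangle\,dt.\tag{5}$$
The first equality follows by unfolding and equivariance. For the second, choose $B\in\Psi^0$ microsupported away from $\mathcal N$ such that $e(t)(1-B)$ is smoothing. Since $Bu$ is smooth, transposition is valid for both terms of $u=Bu+(1-B)u$.

For $F\,dt_1\wedge\dots\wedge dt_k\in\Omega^k(V^\infty)$, the function $t\mapsto\langle u,F(t)\rangle$ is $A$-periodic. Its mean value is
$$\lambda_u(F\,dt_1\wedge\dots\wedge dt_k)=\int\theta(t)\langle u,F(t)\rangle\,dt.$$
The functional $\lambda_u$ vanishes on exact forms, and $\lambda_u(\omega_\varphi)=\langle u,\varphi\rangle$.

Now apply Proposition 5 to the transposed cutoff system. It shows that $\omega_\varphi-E^\top\Pi\varphi$ is exact. So the right side of (5) equals
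$$\lambda_u(E^\top\Pi\varphi)=\lambda_u(\omega_\varphi)=\langle u,\varphi\rangle .$$
Both $u$ and $\int_{\mathbb R^k}\omega$ annihilate constants, so they are equal. ∎

## 7. Unitary representations: proof of Theorem C

Take $T_a=\pi(a)$, $\mathfrak g=\operatorname{Lie}G$ and $\mathrm{Ad}_a=\mathrm{Ad}(a^{-1})$. Define $\Delta$, $H_\chi$ and $U_\chi\subset\mathfrak g^*$ as in §2.

Replace $\Psi^d$ by the space of compactly supported distributions $\kappa$ on $G$ which act in the right regular representation as pseudodifferential operators of order $d$. These left-invariant operators have the usual symbol calculus, with symbols on $\mathfrak g^*$ [St]. They are closed under composition, asymptotic summation and conjugation by elements of $G$. Microlocal partitions of unity and parametrices can therefore be chosen in this class. The map $\kappa\mapsto\pi(\kappa)$ is an algebra homomorphism, and $\pi(\kappa)$ acts on both smooth and distribution vectors.

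We need the analogue of Lemma 1. The hypothesis gives part (a) directly:
$$\|\pi(a)v\|_{\mathcal H^{-m}}\le Ce^{-\delta|a|}\|v\|_{\mathcal H^m}.$$

For part (b), fix an integer $s\ge0$, and let $N$ be minimal with $2N\ge s+m+\dim G+1$. Write a $\chi$-admissible $R$ as $QL^N+S$, as before. The kernels of $Q$ and $S$ lie in $C_c^{s+m}(G)$. Such a kernel absorbs $s$ derivatives on the left and $m$ on the right, so $\pi(Q)$ and $\pi(S)$ map $\mathcal H^{-m}$ boundedly to $\mathcal H^s$. For $\chi(a)\le c$ we obtain
$$\begin{aligned}\|\pi(R)\pi(a)v\|_{\mathcal H^s}&\le C\big(\|L^N\pi(a)v\|_{\mathcal H^{-m}}+\|\pi(a)v\|_{\mathcal H^{-m}}\big)\\&\le C(1+|a|)^{2Nn}e^{-\delta|a|}\,\|v\|_{\mathcal H^{m+2N}}.\end{aligned}$$
Here $m+2N\le s+2m+\dim G+2$.

Sections 4 and 5 use only these two estimates. They now apply with $\mathcal H^\infty$ in place of $V_0^r$, and the identities are computed in a sufficiently negative Sobolev space. Thus (4) holds, with the stated loss of derivatives. This proves the vanishing for $j<k$. The top-degree statement follows by the Cauchy–Schwarz argument in Part 1 of §6. ∎

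## 8. The standard actions: proof of Corollary D

In all three cases, (H1) holds with $\mathfrak g$ the Lie algebra of the transitive group. In case 3, (H2) is the exponential mixing theorem of Gorodnik and Spatzier [GS].

For cases 1 and 2 we use two known facts.

* If no simple factor of $G$ has almost invariant vectors in a unitary representation, then the matrix coefficients of smooth vectors decay exponentially along a split Cartan subgroup, with a bound in a fixed Sobolev norm [KS1, §3], [KM, §3].
* For every irreducible lattice $\Gamma$, the representation $L_0^2(\Gamma\backslash G)$ has this property. This is the strong spectral gap; see the introduction of [KeS].

These facts give case 1 and the assertion about non-uniform lattices.

In case 2, Fourier expansion along the fibres gives
$$L_0^2(M)=L^2_0(\Gamma\backslash G)\oplus\bigoplus_\nu L^2(\Gamma_\nu\backslash G).$$
Here $\nu$ runs over representatives of the nonzero $\Gamma$-orbits in the dual lattice, and $\Gamma_\nu$ is the stabilizer. We show that no simple factor $G_i$ has almost invariant vectors in the sum over $\nu$.

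Let $W_i\subset(\mathbb R^d)^*$ be the $G$-invariant complement of the $G_i$-fixed vectors. The component $\nu_i$ of $\nu$ in $W_i$ is nonzero. Otherwise, since $\Gamma G_i$ is dense in $G$, the closed discrete set $\Gamma\nu$ would be dense in the connected set $G\nu$. Then $\nu$ would be $G$-fixed, contrary to the hypothesis.

The maps $\Gamma_\nu g\mapsto[g^{-1}\nu_i]\in\mathbb P(W_i)$ are equivariant. Pushing forward the squared moduli of almost invariant unit vectors and taking a weak limit would give a $G_i$-invariant probability measure on $\mathbb P(W_i)$. By Furstenberg's lemma [F], such a measure is supported on $G_i$-fixed points. There are none, so (H2) holds in case 2.

For suspensions, the complex of forms along the orbits is the complex $\Omega^*(C^\infty(M))$ of the $\mathbb Z^k$-action. For a quotient by a compact group commuting with $A$, lift the cocycle to $M$ and average the primitive over the group. Weyl chamber flows are the quotients of case 1, for the full split Cartan subgroup, by the compact part of its centralizer. ∎
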